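\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\1}{\mathbf 1}

\title{Recurrence and the almost sure minimal order of sums of random multiplicative functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a Steinhaus random multiplicative function. We prove that its partial sums are almost surely dense in the complex plane, and we determine exactly how close they come to a given point $z$. For nonincreasing $\psi$, the inequality $|\sum_{m\le n}f(m)-z|<\psi(n)$ almost surely has infinitely many solutions if and only if
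$$
\sum_{n\ge3}\frac{\psi(n)^2\sqrt{\log\log n}}{n}=\infty .
$$
We also show that the number of visits to a bounded set obeys a law of large numbers, whose constant is the reciprocal of a critical chaos mass. The planar walk with independent steps has no such law.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
A \emph{Steinhaus random multiplicative function} is a completely multiplicative function $f$ whose values at the primes are independent and uniform on the unit circle. It is the usual model for a Dirichlet character of large conductor. Its partial sums
$$
M_f(x)=\sum_{n\le x}f(n)
$$
trace out a walk in the plane, with steps of length one that are tied together by multiplicativity.

The almost sure behaviour of a walk has two sides: how far it goes, and how closely it returns. The first has been studied for random multiplicative functions since the work of Wintner \cite{Wintner}. Here we solve the second.

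\subsection{Main results}
We write $\log_k$ for the $k$-fold iterated logarithm. Our first result is an integral test.

\begin{theorem}\label{thm:test}
Let $z\in\C$ and let $\psi:[1,\infty)\to(0,\infty)$ be nonincreasing. The probability that
$$
|M_f(n)-z|<\psi(n)\quad\text{for infinitely many }n
$$
is $0$ or $1$ according as the series
$$
\sum_{n\ge3}\frac{\psi(n)^2\sqrt{\log_2n}}{n}
$$
converges or diverges.
\end{theorem}

The next two results count the visits. They involve the random variable $V_\infty\in(0,\infty)$ of Gorodetsky and Wong \cite{GW}. This is a critical chaos mass determined by $f$, and its definition is recalled in Lemma~\ref{lem:inputs}. We write $|B|$ for the Lebesgue measure of $B$.

\begin{theorem}\label{thm:lln}
For every bounded Borel set $B\subset\C$, as $x\to\infty$,
$$
\frac{\#\{n\le x:M_f(n)\in B\}}{\log x\,\sqrt{\log_2x}}\longrightarrow\frac{|B|}{\pi V_\infty}\qquad\text{in }L^1 .
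$$
\end{theorem}

\begin{theorem}\label{thm:poisson}
Let $z\in\C$, let $B\subset\C$ be a bounded Borel set, and put $r_x=(\log x)^{-1/2}(\log_2x)^{-1/4}$. As $x\to\infty$,
$$
\#\{2\le n\le x:M_f(n)\in z+r_xB\}
$$
converges in distribution to a Poisson variable with the random parameter $|B|/(\pi V_\infty)$.
\end{theorem}

\subsection*{Remark}
These theorems concern the Steinhaus model only. In the Rademacher model the walk lives on $\mathbb Z$, and its return to zero is the question of sign changes studied in \cite{AHZ,GouXu}. We do not prove the law of the iterated logarithm for the large values conjectured in \cite{Verreault}.

\subsection{History of the problem}
Wintner's bound $M_f(x)\ll x^{1/2+\varepsilon}$, proved in the Rademacher model, was sharpened by Hal\'asz \cite{Halasz}, Lau--Tenenbaum--Wu \cite{LTW} and Caich \cite{Caich}, among others. Harper showed that the typical size of $M_f(x)$ is $\sqrt x/(\log_2x)^{1/4}$ \cite{HarperLow}, and that almost surely there are values as large as $\sqrt x(\log_2x)^{1/4-o(1)}$ \cite{HarperLarge}. The matching upper bound is due to Durkan and Pearce-Crump \cite{DPC} and to Verreault \cite{Verreault}, who obtained
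$$
|M_f(x)|\ll_\varepsilon\sqrt x(\log_2x)^{1/4}(\log_3x)^{1+\varepsilon}.
$$
For a single large $x$, Gorodetsky and Wong \cite{GW} proved that
\begin{equation}\label{eq:GW}
\frac{(\log_2x)^{1/4}}{\sqrt x}M_f(x)\xrightarrow{d}\sqrt{V_\infty}\,\mathcal G ,
\end{equation}
where $\mathcal G$ is an independent standard complex Gaussian. Hardy \cite{Hardy} had earlier treated the integers with a large prime factor, and Harper--Soundararajan--Xu \cite{HSX} found the limit law in short intervals. None of these results resolves the walk at bounded scales. As far as we know, it was open whether $|M_f(n)|$ tends to infinity.

For walks with independent steps, dimension two is the borderline case of recurrence \cite{ChungFuchs}. Integral tests for close approaches go back to Dvoretzky--Erd\H os \cite{DE} and Spitzer \cite{Spitzer}. Let $S_n$ be a sum of $n$ independent uniform points on the unit circle. The local limit theorem shows that $|S_n-z|<\psi(n)$ has only finitely many solutions when $\sum\psi(n)^2/n<\infty$. Kallianpur and Robbins \cite{KR} proved that
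\begin{equation}\label{eq:KR}
\frac{\#\{n\le x:S_n\in B\}}{\log x}\xrightarrow{d}\frac{|B|}{\pi}\,\mathcal E ,
\end{equation}
where $\mathcal E$ is a standard exponential variable. The convergence in \eqref{eq:KR} does not hold in probability. Thus the multiplicative walk hits shrinking targets that the independent walk misses, and its occupation law is of a different kind.

\subsection{Corollaries of the main results}
The integral test gives recurrence and the minimal order.

\begin{corollary}
Almost surely, the set $\{M_f(n):n\ge1\}$ is dense in $\C$. Moreover, for each $z\in\C$ and $a\in\R$, almost surely
$$
\liminf_{n\to\infty}\,(\log n)^{1/2}(\log_2n)^{3/4}(\log_3n)^{a}\,|M_f(n)-z|=
\begin{cases}0,&a\le1/2,\\ \infty,&a>1/2.\end{cases}
$$
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:test} with $\psi(n)=c(\log n)^{-1/2}(\log_2n)^{-3/4}(\log_3n)^{-a}$ for large $n$ and rational $c>0$. For density, let $z$ run over $\mathbb Q(i)$.
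\end{proof}

We also obtain the law of the closest approach, and an extension of the moment asymptotics of \cite{HarperLow,GW} to negative exponents.

\begin{corollary}
Let $\mathcal E$ be a standard exponential variable independent of $f$. For each $z\in\C$,
$$
\log x\,\sqrt{\log_2x}\min_{2\le n\le x}|M_f(n)-z|^2\xrightarrow{d}V_\infty\mathcal E .
$$
For each $-1<q<0$,
$$
\E|M_f(x)|^{2q}\sim\Gamma(1+q)\,\E V_\infty^q\,\Big(\frac{x}{\sqrt{\log_2x}}\Big)^q .
$$
\end{corollary}

\begin{proof}
For the first assertion take $B$ to be a disc in Theorem~\ref{thm:poisson}. For the second, Lemma~\ref{lem:one} below shows that the left side of \eqref{eq:GW} has a uniformly bounded density for large $x$. This gives the required uniform integrability.
\end{proof}

\subsection{Proof strategy and comparison with earlier work}
As in \cite{HarperLow,HarperLarge,Hardy}, we condition on all but the largest primes. The sum then becomes linear in the remaining variables, and its variance is comparable with an energy $\int|M_f(t)|^2dt/t^2$. The upper bound in \cite{Verreault} needs this energy to be small. We need it to be large, with all negative moments under control. We need the same for the variance of $M_f(n')$ that remains after regression on $M_f(n)$, uniformly in $n'/n$.

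The key step is Lemma~\ref{lem:energy}, which proves this. On the Fourier side it asks for a lower bound on the critical chaos mass of a rapidly oscillating set. Averaging over translates gives such a bound with positive probability, and Ehrhard's inequality raises this to overwhelming probability. That use of Ehrhard's inequality is due to Paouris and Valettas \cite{PV}, and it was applied to Gaussian chaos by Liu and Xie \cite{LiuXie}. We reach the Gaussian setting through the coupling of Saksman and Webb \cite{SW}. To return from Euler products to partial sums, we use the fact that the inverse Euler product is built from shifts in one direction only.

When $n'$ is close to $n$ we use instead the large prime factors of the integers in $(n,n']$, counted by an argument of Erd\H os \cite{Erdos}. Together these estimates bound the second moment of the number of visits in a block $(X,X^{1+\varepsilon}]$. The conditional mean is found from an ergodic form of \eqref{eq:GW}. All three theorems then follow by revealing the blocks one at a time.

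\subsection{Critical chaos and a conjectural almost sure law}
The following heuristic explains the contrast between Theorem~\ref{thm:lln} and \eqref{eq:KR}. For both walks, visits up to time $x$ arrive in clusters of size about $\log x$. The independent walk has about $\log x$ visits in all, so a few clusters decide the count. Critical chaos reduces the typical value of $|M_f(n)|^2$ by a factor $\sqrt{\log_2n}$, but has little effect over short distances. There are then about $\sqrt{\log_2x}$ relevant clusters, and they average out.

We do not expect almost sure convergence in Theorem~\ref{thm:lln}. For the branching random walk, the analogous normalized mass converges in probability but has infinite upper limit \cite{AS}. This suggests the following.

\begin{conjecture}
For a disc $B$, the ratio in Theorem~\ref{thm:lln} almost surely has upper limit $|B|/(\pi V_\infty)$ and lower limit $0$.
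\end{conjecture}

\section{Preliminaries}

\subsection{Notation}
We abbreviate $M=M_f$. Let $P(n)$ be the largest prime factor of $n$, with $P(1)=1$, and let $\F_y=\sigma(f(p):p\le y)$. Put
$$
\Lambda(x)=\frac{x}{\sqrt{\log_2x}},\qquad \beta(y)=\frac{\log y}{\sqrt{\log_2y}},\qquad F_y(s)=\prod_{p\le y}(1-f(p)p^{-s})^{-1}.
$$
For real $u$, define
$$
g(u)=e^{-u/2}M(e^u),\qquad g_y(u)=e^{-u/2}\sum_{n\le e^u,\ P(n)\le y}f(n).
$$
Both vanish for $u<0$, and they agree for $u\le\log y$. The symbol $\|\cdot\|$ denotes the norm of $L^2(\R)$. Implied constants may depend on $z$ and $B$.

\subsection{Probabilistic tools}
We begin with a density bound for linear forms.

\begin{lemma}\label{lem:density}
Let $d\in\{1,2\}$. Let $\xi_j$ be finitely many independent uniform points on the unit circle, and let $a_j\in\C^d$. Suppose that $\Sigma=\sum_ja_ja_j^*$ is invertible and that $a_j^*\Sigma^{-1}a_j\le1/12$ for all $j$. Then $\sum_j\xi_ja_j$ has a density bounded by $O(1/\det\Sigma)$. If $d=1$, this density has Lipschitz constant $O(\Sigma^{-3/2})$.
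\end{lemma}

\begin{proof}
A linear change of variables reduces to $\Sigma=I$. The characteristic function at $\zeta\ne0$ is $\prod_jJ_0(\sqrt{b_j}\,|\zeta|)$, where the numbers $b_j=|\langle\zeta,a_j\rangle|^2/|\zeta|^2$ are at most $1/12$ and sum to $1$. The Bessel function satisfies $|J_0(t)|\le(1+ct^2)^{-1/4}$ for an absolute $c>0$. By concavity, $\log(1+cb_j|\zeta|^2)\ge12b_j\log(1+c|\zeta|^2/12)$. The characteristic function is therefore bounded by $(1+c|\zeta|^2/12)^{-3}$, and Fourier inversion gives both claims.
\end{proof}

The next lemma is a variant of the inequality in \cite{PV}.

\begin{lemma}\label{lem:ehrhard}
Let $\Phi$ be a convex function of a finite-dimensional Gaussian vector. Suppose that $\Prob(\Phi>-K)\ge2c$ and $\Prob(\Phi>K)\le c$, where $K>0$ and $0<c<1/2$. Then $\E e^{-q\Phi}\ll_{c,K,q}1$ for every $q>0$.
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the standard normal distribution function. By Ehrhard's inequality \cite{Ehrhard}, the function $H(t)=\mathcal N^{-1}(\Prob(\Phi\le t))$ is concave. We have $H(-K)\le\mathcal N^{-1}(1-2c)$ and $H(K)\ge\mathcal N^{-1}(1-c)$. Hence $H(t)\le C'-c'|t|$ for $t\le-K$, where $C'$ and $c'>0$ depend only on $c$ and $K$. Thus $\Phi$ has a Gaussian lower tail.
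\end{proof}

\subsection{Number theoretic tools}
We use the prime number theorem, Dickman's theorem and the fundamental lemma of the sieve in their standard forms. Mertens' theorem gives, for large $y$,
\begin{equation}\label{eq:mertens}
\prod_{y_0<p\le y}(1-p^{\sigma-1})^{-1}\ll\frac{\log y}{\log(2y_0)}\qquad(1\le y_0\le y,\ 0\le\sigma\le1/\log y).
\end{equation}
By Ingham's theorem \cite{Ingham}, for large $x$ every interval $I\subset[1,x]$ of length at least $x^{2/3}$ contains $\gg|I|/\log x$ primes.

For $n\ge16$ put $\delta=\delta(n)=(\log_2n)^{-1/10}$. Call $n$ \emph{regular} if, for every integer $1\le h\le n^{1-\delta}$, at least $\delta h/2$ of the integers $m\in(n,n+h]$ satisfy $P(m)>\max(h,n^\delta)$.

\begin{lemma}\label{lem:regular}
The regular integers have natural density one.
\end{lemma}

\begin{proof}
Suppose first that $n^\delta<h\le n^{1-\delta}$, and let $R$ count the $m\in(n,n+h]$ with $P(m)>h$. The product of the other $h-R$ integers divides $h!\binom{n+h}{h}$ and has no prime factor above $h$. Every prime power dividing the binomial coefficient is at most $2n$. Hence $n^{h-R}\le h^h(2n)^{\pi(h)}$. For large $n$ this gives $R\ge\delta h-2\pi(h)\ge\delta h/2$.

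Thus each large irregular $n$ has an $h\le n^\delta$ for which more than half of the integers in $(n,n+h]$ are $n^\delta$-smooth. Let $n_1$ be the least irregular integer in $(N,2N]$, with associated length $h_1$. Let $n_2$ be the least one that is at least $n_1+h_1$, and so on. The intervals $(n_i,n_i+h_i]$ are disjoint, and $(N,2N]$ contains at most $\sum h_i$ irregular integers. This sum is at most twice the number of $(2N)^{\delta(N)}$-smooth integers up to $3N$, which is $o(N)$.
\end{proof}

\subsection{Critical chaos and energy}
The Fourier transform of $g_y$ is
\begin{equation}\label{eq:fourier}
\int_\R g_y(u)e^{-itu}\,du=\frac{F_y(1/2+it)}{1/2+it}.
\end{equation}
The process $t\mapsto F_y(1/2+it)$ is stationary, since $(f(p)p^{-i\tau})_p$ has the same law for all $\tau$. For $a\ge0$ put
$$
m_{y,a}(dt)=\sqrt{\log_2y}\;\frac{|F_y(\frac12+\frac{a}{2\log y}+it)|^2}{\E|F_y(\frac12+\frac{a}{2\log y}+it)|^2}\,dt .
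$$
We quote three results.

\begin{lemma}\label{lem:inputs}
The following statements hold.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item For large $y$, one has $\E\|g_y\|^{4/3}\ll\beta(y)^{2/3}$.
\item There is a non-atomic random Radon measure $m_\infty$ on $\R$ with the following property. If $a\ge0$ is fixed and $\phi$ is either the indicator of a bounded interval or a continuous function with $\phi(t)\ll(1+t^2)^{-1}$, then $\int\phi\,dm_{y,a}\to\int\phi\,dm_\infty$ in probability as $y\to\infty$. The variable
$$
V_\infty=\frac1{2\pi}\int_\R\frac{m_\infty(dt)}{1/4+t^2}
$$
is almost surely positive and finite.
\item One can couple $f$ with independent standard complex Gaussians $Z_p$ so that
$$
\mathcal D=\sup_{y\ge2}\,\sup_{0\le t\le1}\Big|\log|F_y(1/2+it)|-\Re\sum_{p\le y}Z_pp^{-1/2-it}\Big|
$$
satisfies $\E e^{q\mathcal D}<\infty$ for all $q>0$.
\end{enumerate}
\end{lemma}

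Part (i) is due to Harper \cite{HarperLow}, and is the case $q=2/3$ of \cite[Lemma~2.6]{Verreault}. Part (ii) is in \cite[Theorem~1.1, Corollary~1.2 and Theorem~1.3]{GW}. Part (iii) is in \cite[Theorem~1.7]{SW}.

We need \eqref{eq:GW} at two points simultaneously. Weighted versions of \eqref{eq:GW} are treated in \cite{GW}. For completeness we deduce the case we use from part (ii), by Stein's method.

\begin{lemma}\label{lem:clt}
Fix $v>0$ and $c_1,c_2\in\C$. Put $H=c_1g+c_2g(\cdot-v)$ and
$$
V_c=\frac1{2\pi}\int_\R\frac{|c_1+c_2e^{-ivt}|^2}{1/4+t^2}\,m_\infty(dt).
$$
For every bounded $\sigma(f)$-measurable variable $W$, as $L\to\infty$,
$$
\E\big[W\exp\big(i(\log L)^{1/4}\Re H(L)\big)\big]\to\E\big[We^{-V_c/4}\big].
$$
\end{lemma}

\begin{proof}
Put $y=e^L$, $\ell=\log L$ and $y_0=\exp(L/\ell^2)$, and let $H_y=c_1g_y+c_2g_y(\cdot-v)$. Define
$$
Q=\frac{\sqrt\ell}{L}\int_0^L|H(u)|^2\,du,\qquad Q_0=\sqrt\ell\,\|H_{y_0}\|^2\prod_{p\le y_0}(1-1/p).
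$$
Plancherel's theorem and Lemma~\ref{lem:inputs}(ii) give $Q_0\to V_c$ in probability. Let $\rho$ be Dickman's function, so that $L^{-1}\prod_{p\le y}(1-p^{-1-a/L})^{-1}\to\int_0^\infty\rho(s)e^{-as}ds$. The same argument shows that, for each $a\ge0$,
$$
\sqrt\ell\int_0^\infty|H_y(sL)|^2e^{-as}\,ds\to V_c\int_0^\infty\rho(s)e^{-as}\,ds
$$
in probability. Since $\rho=1$ on $[0,1]$, the continuity theorem for Laplace transforms gives $Q\to V_c$ in probability. By orthogonality and the fundamental lemma,
$$
\E[Q\mid\F_{y_0}]\le\frac{\sqrt\ell}{L}\|H_{y_0}\|^2\sum_{\substack{m\le y\\ p\mid m\Rightarrow p>y_0}}\frac1m=(1+o(1))Q_0 .
$$
Writing $|Q-Q_0|=2(Q_0-Q)_++Q-Q_0$, we find for every fixed $K$ that
\begin{equation}\label{eq:scheffe}
\E\,\1_{\{Q_0\le K\}}|Q-Q_0|\to0 .
\end{equation}

Write $S=\ell^{1/4}H(L)=\sum_{n\le y}a_nf(n)$, where $a_n\ll\ell^{1/4}y^{-1/2}$. The terms with $p\mid n$ sum to
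$$
T_p=\ell^{1/4}f(p)p^{-1/2}H(L-\log p).
$$
The numbers $1-L^{-1}\sum_{p\mid n,\,p>y_0}\log p$ lie in $[0,1]$ and have mean $O(\ell^{-2})$ over $n\le y$. Hence $S-L^{-1}\sum_{p>y_0}T_p\log p\to0$ in $L^2$. Also
$$
\frac1L\sum_{p>y_0}|T_p|^2\log p-Q\to0\quad\text{in }L^1 .
$$
To see this, apply the prime number theorem on intervals of length $1/L$ in $\log p$. One has $\E|H(u)|^2\ll1$ for all $u$, and $\E|H(u)-H(u')|^2\ll1/L$ for $u\ge2\ell$ and $|u-u'|\le1/L$. The total error is therefore $O(\sqrt{\ell/L}+\ell^{-3/2})$.

Now $S-T_p$ does not involve $f(p)$, while $T_p$ and $T_p^2$ have mean zero in $f(p)$. If $W_0$ is a bounded $\F_{y_0}$-measurable variable, $p>y_0$ and $0\le\tau\le1$, then Taylor's formula gives
$$
\E\big[W_0\,i\Re T_p\,e^{i\tau\Re S}\big]=-\frac\tau2\,\E\big[W_0|T_p|^2e^{i\tau\Re S}\big]+O(\E|T_p|^3).
$$
The standard bound $\E|\sum b_mf(m)|^4\le(\sum d(m)|b_m|^2)^2$, with $d$ the divisor function, gives $\E|T_p|^3\ll L^3p^{-3/2}$. We sum over $p>y_0$ with weights $(\log p)/L$ and obtain
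$$
\E\big[W_0(i\Re S+\tau Q/2)e^{i\tau\Re S}\big]=o(1).
$$

We may assume that $W$ depends on finitely many primes. The last display and \eqref{eq:scheffe} show that
$$
\tau\mapsto\E\big[W\1_{\{Q_0\le K\}}\exp\big(i\tau\Re S+(\tau^2-1)Q_0/4\big)\big]
$$
has derivative $o(1)$ uniformly on $[0,1]$. Compare $\tau=0$ with $\tau=1$, and then let $K\to\infty$.
\end{proof}

Since $m_\infty$ has no atoms, the limiting Gaussian process is ergodic given $m_\infty$. We use this in the following form.

\begin{lemma}\label{lem:ergodic}
Fix $\gamma>0$ and put $\varphi(w)=(\pi\gamma)^{-1}\exp(-|w|^2/\gamma)$. As $X\to\infty$ and $X'/X\to\infty$,
$$
\frac1{\log(X'/X)}\sum_{X<n\le X'}\frac1n\,\varphi\Big(\frac{M(n)}{\sqrt{\Lambda(n)}}\Big)\to\frac1{\pi(V_\infty+\gamma)}\qquad\text{in }L^2 .
$$
\end{lemma}

\begin{proof}
Put
$$
Y(u)=\varphi\big((\log u)^{1/4}g(u)\big)-\frac1{\pi(V_\infty+\gamma)},\qquad c(v)=\frac1{2\pi V_\infty}\int_\R\frac{e^{ivt}\,m_\infty(dt)}{1/4+t^2}.
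$$
By Lemma~\ref{lem:clt}, the pair $(\log u)^{1/4}(g(u),g(u-v))$ converges in law jointly with $m_\infty$. Given $m_\infty$, the limit is a complex Gaussian pair with variances $V_\infty$ and correlation of modulus $|c(v)|$. Hence
$$
\lim_{u\to\infty}\E Y(u)Y(u-v)=\frac1{\pi^2}\E\Big[\frac1{(V_\infty+\gamma)^2-V_\infty^2|c(v)|^2}-\frac1{(V_\infty+\gamma)^2}\Big]\le\frac{\E|c(v)|^2}{\gamma^2}.
$$
As $Y$ is bounded, for fixed $U$ this gives
$$
\limsup_{u_0\to\infty}\E\Big(\frac1U\int_{u_0}^{u_0+U}Y(u)\,du\Big)^2\le\frac2{\gamma^2U}\int_0^U\E|c(v)|^2\,dv .
$$
By Wiener's lemma the right side tends to zero as $U\to\infty$. Splitting $[\log X,\log X']$ into intervals of length $U$ shows that the average of $Y$ over it tends to zero in $L^2$. This average differs from the corresponding sum by a deterministic $o(1)$.
\end{proof}

\section{Lower tails for the energy}

\subsection{The mass of an arbitrary set}
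Let $\mu_y(dt)=\beta(y)^{-1}|F_y(1/2+it)|^2dt$, so that $\mu_y\asymp m_{y,0}$. The next bound does not depend on the shape of the set.

\begin{lemma}\label{lem:mass}
Let $q>0$. Uniformly for large $y$, for $T\ge1$, and for Borel sets $A\subset[0,2\pi T]$ with $|A|\ge T/2$,
$$
\E\big(\mu_y(A)/T\big)^{-q}\ll_q1 .
$$
In particular, $\E V_\infty^{-q}<\infty$.
\end{lemma}

\begin{proof}
At most $8T$ intervals $[j,j+1]$ are needed to cover $A$. At least $T/4$ of them meet $A$ in measure at least $1/32$. By Jensen's inequality and stationarity, it suffices to bound $\E\mu_y(A)^{-q}$ when $A\subset[0,1]$ and $|A|\ge1/32$.

The measure $m_\infty$ is stationary and nonzero, so it charges $[0,1]$ with positive probability. By Lemma~\ref{lem:inputs}(ii), there are $c_0,C_0>0$ such that for all large $y$ the event
$$
\mu_y([0,1])\ge c_0,\qquad\mu_y([-1,2])\le C_0
$$
has probability at least $c_0$. On this event,
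$$
\int_{-1}^1\mu_y(A+\tau)\,d\tau\ge|A|\,\mu_y([0,1])\ge c_0/32,
$$
and the integrand is at most $C_0$. It is therefore at least $c_0/128$ on a set of $\tau$ of measure at least $c_0/(64C_0)$. Taking expectations and using stationarity,
$$
\Prob\big(\mu_y(A)\ge c_0/128\big)\ge\frac{c_0^2}{128C_0}.
$$
On the other hand, Lemma~\ref{lem:inputs}(i) gives $\Prob(\mu_y(A)>K)\ll K^{-2/3}$.

In the coupling of Lemma~\ref{lem:inputs}(iii), put
$$
\Phi=\log\Big(\frac1{\beta(y)}\int_A\exp\Big(2\Re\sum_{p\le y}Z_pp^{-1/2-it}\Big)dt\Big).
$$
This is a convex function of $(Z_p)_{p\le y}$, and $|\Phi-\log\mu_y(A)|\le2\mathcal D$. The two probability bounds above show that Lemma~\ref{lem:ehrhard} applies with absolute $c$ and $K$. By Cauchy--Schwarz, $\E\mu_y(A)^{-q}\le(\E e^{-2q\Phi}\,\E e^{4q\mathcal D})^{1/2}\ll_q1$.

The last assertion follows from Fatou's lemma, since $V_\infty\gg m_\infty([0,1])$.
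\end{proof}

\subsection{The energy left after regression}
For $y\ge16$ and $0<v\le\frac12\log y$, define
$$
D(y,v)=\min_{\lambda\in\C}\int_0^{\log y}|g(u)-\lambda g(u-v)|^2\,du .
$$
The integrand equals $e^{-u}$ for $0\le u<\min(v,\log2)$, so
\begin{equation}\label{eq:trivial}
D(y,v)\ge\tfrac12\min(v,1).
\end{equation}

\begin{lemma}\label{lem:energy}
For every $q\ge1$,
$$
\big(\E D(y,v)^{-q}\big)^{1/q}\ll_q\frac1{\beta(y)}\times
\begin{cases}1,&1\le v\le\frac12\log y,\\ v^{-1}(\log_2y)^{1/20},&0<v<1.\end{cases}
$$
\end{lemma}

\begin{proof}
Put $\omega=\min(v,1)$ and $\ell=\log_2y$. By \eqref{eq:trivial} we may take $y$ large in terms of $q$. It suffices to show for every $q$ that
\begin{equation}\label{eq:goal}
\Prob\big(D(y,v)<\omega\beta(y)/\tau\big)\ll_q\tau^{-q},
\end{equation}
where $\tau$ is large in terms of $q$, and where $\tau\ge\ell^{1/20}$ if $v<1$. By \eqref{eq:trivial} we may also assume that $\tau\le2\log y$. Set
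$$
k=(3q+22)\log\tau,\qquad y_1=y^{1/k},\qquad\sigma=1/\log y_1 .
$$
Then $k\ll_q\ell$ and $\log_2y_1\asymp\ell$. For $\lambda\in\C$ put
$$
H_\lambda=g_{y_1}-\lambda g_{y_1}(\cdot-v),\qquad b(\lambda)=|1-\lambda|^2+\omega(1+|\lambda|^2).
$$
We bound $\|H_\lambda\|$ from below, show that little of it lies beyond $\log y$, and then restore the primes in $(y_1,y]$.

\emph{Step 1: the whole line.}
Let $T=1/\omega$. For $1\le j\le4$, let $A_j$ be the set of $t\in[0,2\pi T]$ for which $e^{-ivt}$ lies in the $j$-th closed quadrant. Then $|A_j|\ge\frac{\pi}{2v}\lfloor vT\rfloor\ge T/2$. By Lemma~\ref{lem:mass}, the variable
$$
\Theta=\min\big\{\mu_{y_1}([0,1]),\ \mu_{y_1}(A_1)/T,\dots,\mu_{y_1}(A_4)/T\big\}
$$
satisfies
\begin{equation}\label{eq:bad1}
\Prob(\Theta<\tau^{-1/3})\ll_q\tau^{-q}.
\end{equation}
We claim that, for all $\lambda$,
\begin{equation}\label{eq:whole}
\|H_\lambda\|^2=\frac{\beta(y_1)}{2\pi}\int_\R\frac{|1-\lambda e^{-ivt}|^2}{1/4+t^2}\,\mu_{y_1}(dt)\gg b(\lambda)\beta(y_1)\Theta .
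\end{equation}
The equality follows from \eqref{eq:fourier}. For each $\lambda$ there is a $j$ with $\Re(\lambda e^{-ivt})\le0$ on $A_j$, and this set contributes $\gg\omega(1+|\lambda|^2)\Theta$ to the integral. This proves the claim if $v\ge1$ or $|1-\lambda|\le2v|\lambda|$. Otherwise $|1-\lambda e^{-ivt}|\ge|1-\lambda|/2$ on $[0,1]$, and the integral is also $\gg|1-\lambda|^2\Theta$.

\emph{Step 2: the tail.}
Put
$$
R=\int_{\frac12\log y}^\infty|g_{y_1}(u)|^2du+\frac{\1_{\{v<1\}}}{v}\int_{\log y}^\infty|g_{y_1}(u)-g_{y_1}(u-v)|^2du .
$$
Then
\begin{equation}\label{eq:tail}
\int_{\log y}^\infty|H_\lambda(u)|^2du\ll b(\lambda)R .
\end{equation}
This is immediate for $v\ge1$, and for $v<1$ we write $H_\lambda=(1-\lambda)g_{y_1}+\lambda(g_{y_1}-g_{y_1}(\cdot-v))$. We show that
\begin{equation}\label{eq:bad2}
\Prob(R>\beta(y_1)/\tau)\ll_q\tau^{-q}.
\end{equation}

Suppose that $v<1$. We have
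$$
g_{y_1}(u)-g_{y_1}(u-v)=e^{-u/2}\sum_{\substack{e^{u-v}<n\le e^u\\P(n)\le y_1}}f(n)-(1-e^{-v/2})g_{y_1}(u-v).
$$
Orthogonality, Rankin's trick and \eqref{eq:mertens} give
$$
\E R\ll\sum_{P(n)\le y_1}\frac1{\max(n,\sqrt y)}\le y^{-\sigma/2}\prod_{p\le y_1}(1-p^{\sigma-1})^{-1}\ll e^{-k/2}\log y_1 .
$$
Since $\log y_1\le\sqrt\ell\,\beta(y_1)\le\tau^{10}\beta(y_1)$, Markov's inequality gives \eqref{eq:bad2}.

Suppose now that $v\ge1$, and put $y_0=\exp(\sqrt{\log y})$. Orthogonality in the primes above $y_0$ gives
$$
\E[R\mid\F_{y_0}]\le e^{-k/2}\prod_{y_0<p\le y_1}(1-p^{\sigma-1})^{-1}\int_0^\infty e^{\sigma u}|g_{y_0}(u)|^2du .
$$
By convexity, $e^{\sigma u}-1\le\sigma(\log y_0)e^{u/\log y_0}$. Hence, by \eqref{eq:mertens}, the last integral exceeds $\|g_{y_0}\|^2$ by a variable of mean $O(\sigma\log^2y_0)=O(k)$. Since $k\le\beta(y_0)$, Jensen's inequality and Lemma~\ref{lem:inputs}(i) give
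$$
\E R^{2/3}\ll\Big(e^{-k/2}\frac{\log y_1}{\log y_0}\beta(y_0)\Big)^{2/3}\ll\big(e^{-k/2}\beta(y_1)\big)^{2/3}.
$$
Markov's inequality again gives \eqref{eq:bad2}.

\emph{Step 3: the large primes.}
On $L^2(\R)$, let $\Pi$ be multiplication by $\1_{(-\infty,\log y]}$, and let $\mathsf S_p$ be the right shift by $\log p$. Put
$$
\mathsf G=\prod_{y_1<p\le y}\big(1-f(p)p^{-1/2}\mathsf S_p\big).
$$
Then $\mathsf Gg_y=g_{y_1}$. Since only right shifts occur, $\Pi\mathsf G=\Pi\mathsf G\Pi$. Therefore
$$
\Pi H_\lambda=\Pi\mathsf G\Pi\big(g_y-\lambda g_y(\cdot-v)\big).
$$
The functions $\Pi H_\lambda$ span a space of dimension at most two. Choose an $\F_{y_1}$-measurable orthonormal basis $(e_i)$ of it, and put $\Xi=\sum_i\|\mathsf G^*e_i\|^2$. By Cauchy--Schwarz, for all $\lambda$,
\begin{equation}\label{eq:dual}
\|\Pi H_\lambda\|^2=\sum_i|\langle\Pi H_\lambda,e_i\rangle|^2\le\Xi\int_0^{\log y}|g(u)-\lambda g(u-v)|^2du .
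\end{equation}
By Plancherel's theorem, $\|\mathsf G^*e_i\|^2$ is the average of $\prod_{y_1<p\le y}|1-f(p)p^{-1/2-it}|^2$ against a probability measure in $t$ that is independent of these $f(p)$. Jensen's inequality gives
$$
\E\Xi^{4q}\ll_q\prod_{y_1<p\le y}\big(1+O_q(1/p)\big)\ll_qk^{O_q(1)},
$$
and so
\begin{equation}\label{eq:bad3}
\Prob(\Xi>\tau^{1/3})\ll_q\tau^{-q}.
\end{equation}

Outside the events in \eqref{eq:bad1}, \eqref{eq:bad2} and \eqref{eq:bad3}, the bounds \eqref{eq:whole} and \eqref{eq:tail} give $\|\Pi H_\lambda\|^2\gg\omega\beta(y_1)\tau^{-1/3}$ for all $\lambda$. Then \eqref{eq:dual} gives $D(y,v)\gg\omega\beta(y)\tau^{-2/3}/k$. For large $\tau$ this exceeds $\omega\beta(y)/\tau$, which proves \eqref{eq:goal}.
\end{proof}

\section{Visits within a block}

Fix $z\in\C$ and a bounded Borel set $B$. For $0<r\le1$, put $B_r=z+rB$. Throughout this section $n$ is large and $\ell=\log_2n$.

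\subsection{One time and two times}
For $16\le K\le n^{1/20}$ we have
\begin{equation}\label{eq:linear}
M(n)=\sum_{\substack{m\le n\\P(m)\le n/K}}f(m)+\sum_{p>n/K}f(p)M(n/p).
\end{equation}
The conditional variance of the second sum is the $\F_K$-measurable variable
$$
V(n,K)=\sum_{p>n/K}|M(n/p)|^2 .
$$
The primes in $(n/2,n]$ show that $V(n,K)\gg n/\log n$.

\begin{lemma}\label{lem:one}
Let $K=n^\eta$ with $16\le K\le n^{1/20}$. For every $q\ge1$,
$$
\E V(n,K)^{-q}\ll_q(\eta\Lambda(n))^{-q}.
$$
Given $\F_{n/K}$, the variable $M(n)$ has a density bounded by $O(V(n,K)^{-1})$, with Lipschitz constant $O(V(n,K)^{-3/2})$. In particular, $M(n)$ has a density bounded by $O(1/\Lambda(n))$.
\end{lemma}

\begin{proof}
The substitution $t=ne^{-u}$ gives
$$
\int_{n/K}^n|M(n/t)|^2dt=n\int_0^{\log K}|g(u)|^2du\ge nD(K,1)\ge n/2 .
$$
The integrand on the left is a step function with at most $K$ steps and is at most $K^2$. The steps shorter than $n^{2/3}$ contribute at most $K^3n^{2/3}=o(n)$. Ingham's theorem on the other steps gives $V(n,K)\gg nD(K,1)/\log n$. The moment bound now follows from Lemma~\ref{lem:energy}. Each coefficient in \eqref{eq:linear} satisfies $|M(n/p)|^2\le K^2=o(V(n,K))$, so Lemma~\ref{lem:density} gives the rest.
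\end{proof}

\begin{lemma}\label{lem:far}
If $n+n^{0.99}\le n'\le n^{1.02}$, then
$$
\Prob\big(M(n)\in B_r,\ M(n')\in B_r\big)\ll\frac{r^4}{\Lambda(n)}\times
\begin{cases}1/\Lambda(n'),&n'\ge en,\\ \ell^{11/20}/(n'-n),&n'<en.\end{cases}
$$
\end{lemma}

\begin{proof}
Put $Y=n^{0.97}$, $K=n'/Y$ and $v=\log(n'/n)$. Then $n^{0.03}\le K\le n^{0.05}$ and $n^{-0.01}\ll v\le\frac12\log K$. Let $V=V(n,n^{0.03})$ and
$$
V'=\min_{\lambda\in\C}\sum_{p>Y}|M(n'/p)-\lambda M(n/p)|^2 .
$$
The minimizing $\lambda$ satisfies $|\lambda|^2\le V^{-1}\sum_{p>Y}(n'/p)^2\ll K^2$. For this $\lambda$, the function $\phi(t)=M(n'/t)-\lambda M(n/t)$ has $O(K)$ steps on $(Y,n']$ and is $O(K^2)$ there. Moreover,
$$
\int_Y^{n'}|\phi(t)|^2dt=n'\int_0^{\log K}|g(u)-\lambda e^{-v/2}g(u-v)|^2du\ge n'D(K,v)\gg n^{0.99}.
$$
The steps shorter than $(n')^{2/3}$ contribute $O(K^5(n')^{2/3})=O(n^{0.93})$. By Ingham's theorem,
\begin{equation}\label{eq:residual}
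V'\gg\frac{n'D(K,v)}{\log n}\gg\frac{n^{0.99}}{\log n}.
\end{equation}

Given $\F_Y$, the pair $(M(n),M(n'))$ is a constant plus $\sum_{p>Y}f(p)a_p$, where $a_p=(M(n/p),M(n'/p))$. In the notation of Lemma~\ref{lem:density}, $\det\Sigma=VV'$ and
$$
a_p^*\Sigma^{-1}a_p=\frac{|M(n/p)|^2}{V}+\frac{|\phi(p)|^2}{V'}=o(1).
$$
The probability is therefore $\ll r^4\,\E(VV')^{-1}$. We conclude by Cauchy--Schwarz, Lemma~\ref{lem:one}, \eqref{eq:residual} and Lemma~\ref{lem:energy}.
\end{proof}

\begin{lemma}\label{lem:near}
If $n$ is regular and $\delta=\delta(n)$, then
$$
\sum_{1\le h\le n^{1-\delta}}\Prob\big(M(n)\in B_r,\ M(n+h)\in B_r\big)\ll\frac{r^2}{\Lambda(n)}\,\ell^{1/5}(r+r^2\log n).
$$
\end{lemma}

\begin{proof}
Fix $h$, and put $\Delta=M(n+h)-M(n)$, $K=n^{\delta/4}$ and $V=V(n,K)$. Let $\mathcal P$ be the set of primes in $(n/K,n]$ that divide no integer in $(n,n+h]$. Each of these integers has at most one prime factor above $n/K$, so
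$$
\sum_{p\in\mathcal P}|M(n/p)|^2\ge V-hK^2\ge V/2 .
$$
Condition on $f(p)$ for $p\notin\mathcal P$. This determines $\Delta$, and by Lemma~\ref{lem:density} the conditional density of $M(n)$ is $O(1/V)$. The probability in question is therefore
$$
\ll\int_{B_r}\E\big[V^{-1}\1_{\{w+\Delta\in B_r\}}\big]\,dw .
$$

Let $m_1,\dots,m_R$ be the integers in $(n,n+h]$ whose largest prime factor exceeds $\max(h,n^\delta)$. Regularity gives $R\ge\delta h/2$, and in particular $R\ge1$. The prime $P(m_i)$ divides no other integer of the interval, and it exceeds $K$. Condition on $f(p)$ for all $p$ other than these $R$ primes. Then $V$ is determined, and $\Delta$ is a constant plus $R$ independent uniform points on the unit circle. The conditional probability that $w+\Delta\in B_r$ is always $O(r)$. If $h\ge24/\delta$, then $R\ge12$ and it is $O(r^2/(\delta h))$ by Lemma~\ref{lem:density}. Finally, $\E V^{-1}\ll1/(\delta\Lambda(n))$ by Lemma~\ref{lem:one}. Sum over $h$ and use $\delta^{-2}=\ell^{1/5}$.
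\end{proof}

\subsection{The number of visits}
Fix $0<\varepsilon\le1/100$, and define
$$
N(X,r)=\#\{X<n\le X^{1+\varepsilon}:n\text{ regular},\ M(n)\in B_r\},\qquad\kappa(X,r)=r^2\log X\sqrt{\log_2X}.
$$

\begin{lemma}\label{lem:block}
Write $N=N(X,r)$ and $\kappa=\kappa(X,r)$. As $X\to\infty$, uniformly for $0<r\le1$,
\begin{equation}\label{eq:second}
\E N\ll\varepsilon\kappa,\qquad\E N(N-1)\ll\varepsilon^2\kappa^2+o(\kappa+\kappa^2),
\end{equation}
with implied constants independent of $\varepsilon$, and
\begin{equation}\label{eq:first}
\E\Big|\frac{\E[N\mid\F_X]}{\kappa}-\frac{\varepsilon|B|}{\pi V_\infty}\Big|\to0 .
\end{equation}
\end{lemma}

\begin{proof}
The sum of $r^2/\Lambda(n)$ over the block is $O(\varepsilon\kappa)$. The bound for $\E N$ thus follows from Lemma~\ref{lem:one}. Fix a regular $n$ in the block, and sum $\Prob(M(n)\in B_r,\,M(n')\in B_r)$ over $n<n'\le X^{1+\varepsilon}$. We use Lemma~\ref{lem:near} for $n'-n\le n^{1-\delta}$ and Lemma~\ref{lem:far} otherwise. The sum is
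$$
\ll\frac{r^2}{\Lambda(n)}\Big(\ell^{1/5}(r+r^2\log n)+r^2\ell^{11/20}\delta\log n+\varepsilon\kappa\Big).
$$
Since $\ell^{11/20}\delta=\ell^{9/20}$ and $r\le(1+\kappa)/\sqrt{\log X}$, the bracket is $\varepsilon\kappa+o(1+\kappa)$. Summing over $n$ proves \eqref{eq:second}.

For \eqref{eq:first}, fix $0<\eta<\varepsilon$ and $\gamma>0$. Let $N'$ count all $n\in(X^{1+\eta},X^{1+\varepsilon}]$ with $M(n)\in B_r$, regular or not. Lemmas~\ref{lem:regular} and~\ref{lem:one} give $\E|N-N'|\ll(\eta+o(1))\kappa$. For $n$ in this range, let $\nu_n$ be the density of $M(n)$ given $\F_X$, and let $\mathcal L_n$ be its Lipschitz constant. Lemma~\ref{lem:one} with $K=n/X$ gives $\E\mathcal L_n\ll(\eta\Lambda(n))^{-3/2}$. With $\varphi$ as in Lemma~\ref{lem:ergodic},
\begin{align*}
\Prob(M(n)\in B_r\mid\F_X)&=r^2|B|\big(\nu_n(0)+O(\mathcal L_n)\big),\\
\frac1{\Lambda(n)}\E\Big[\varphi\Big(\frac{M(n)}{\sqrt{\Lambda(n)}}\Big)\,\Big|\,\F_X\Big]&=\nu_n(0)+O\big(\sqrt{\gamma\Lambda(n)}\,\mathcal L_n\big).
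\end{align*}
Eliminate $\nu_n(0)$ and sum over $n$. Up to an error of $L^1$ norm $O(\sqrt\gamma\,\eta^{-3/2})+o(1)$, the variable $\E[N'\mid\F_X]/\kappa$ equals
$$
|B|\,\E\Big[\frac1{\log X}\sum_{X^{1+\eta}<n\le X^{1+\varepsilon}}\frac1n\,\varphi\Big(\frac{M(n)}{\sqrt{\Lambda(n)}}\Big)\,\Big|\,\F_X\Big].
$$
By Lemma~\ref{lem:ergodic} and martingale convergence, this tends to $(\varepsilon-\eta)|B|/(\pi(V_\infty+\gamma))$ in $L^1$. Since $\E V_\infty^{-2}<\infty$, the upper limit of the expression in \eqref{eq:first} is $O(\eta+\gamma+\sqrt\gamma\,\eta^{-3/2})$. Let $\gamma\to0$ and then $\eta\to0$.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:test}]
For large $n$, Lemma~\ref{lem:one} gives $\Prob(|M(n)-z|<\psi(n))\ll\psi(n)^2/\Lambda(n)$. The Borel--Cantelli lemma settles the convergent case.

Suppose that the series diverges, and put $x_k=\exp(e^k)$. The terms with $x_k<n\le x_{k+1}$ contribute $O(\psi(x_k)^2e^k\sqrt k)$. Hence the numbers
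$$
\kappa_k=\min\{1,\psi(x_{k+1})^2e^k\sqrt k\}
$$
have infinite sum. Choose $r_k$ with $\kappa(x_k,r_k)=\kappa_k$, so that $r_k\le\min(1,\psi(x_{k+1}))$. Take $B$ to be the open unit disc and $\varepsilon=1/100$, and put $N_k=N(x_k,r_k)$. This variable is $\F_{x_{k+1}}$-measurable, and each $n$ that it counts satisfies $|M(n)-z|<\psi(n)$. By L\'evy's conditional Borel--Cantelli lemma, it suffices to show that
$$
\sum_k\Prob(N_k\ge1\mid\F_{x_k})=\infty\quad\text{almost surely}.
$$

Write the $k$-th term as $\kappa_k\zeta_k$. Conditional Cauchy--Schwarz gives
$$
\Big(\frac{\E[N_k\mid\F_{x_k}]}{\kappa_k}\Big)^2\le\zeta_k\,\frac{\E[N_k^2\mid\F_{x_k}]}{\kappa_k}.
$$
The left side tends to $(\varepsilon/V_\infty)^2>0$ in probability by \eqref{eq:first}. The last factor has bounded mean by \eqref{eq:second}. Therefore
\begin{equation}\label{eq:tight}
\lim_{c\to0}\,\limsup_{k\to\infty}\,\Prob(\zeta_k<c)=0 .
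\end{equation}
Suppose that the event $\mathcal A=\{\sum_k\kappa_k\zeta_k\le C\}$ has positive probability for some $C$. By \eqref{eq:tight}, $\E[\1_{\mathcal A}\zeta_k]$ is bounded below by a positive constant for large $k$. Then $C\ge\sum_k\kappa_k\E[\1_{\mathcal A}\zeta_k]=\infty$, a contradiction.
\end{proof}

The other two proofs use a common decomposition. Fix $0<\varepsilon\le1/100$ and choose $J$ with $(1+\varepsilon)^{-J}\le\varepsilon$. For $0\le j<J$ put
$$
t_j=(1+\varepsilon)^{j-J},\qquad X_j=x^{t_j},\qquad N_j=N(X_j,r),\qquad\alpha_j=\frac{\varepsilon t_j|B|}{\pi V_\infty}.
$$
The blocks $(X_j,X_j^{1+\varepsilon}]$ partition $(X_0,x]$. With $\kappa=\kappa(x,r)$, we have
$$
\kappa(X_j,r)=(t_j+o(1))\kappa,\qquad\sum_j\varepsilon t_j=1+O(\varepsilon),\qquad\sum_j(\varepsilon t_j)^2\le\varepsilon .
$$
Let $n_0$ be a large constant. By Lemmas~\ref{lem:regular} and~\ref{lem:one},
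\begin{equation}\label{eq:omitted}
\E\Big|\#\{n_0<n\le x:M(n)\in B_r\}-\sum_jN_j\Big|\ll(\varepsilon+o(1))\kappa .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:lln}]
Take $z=0$ and $r=1$, so that $\kappa\to\infty$. The variables $N_j-\E[N_j\mid\F_{X_j}]$ are martingale differences. By \eqref{eq:second},
$$
\E\Big(\sum_j\big(N_j-\E[N_j\mid\F_{X_j}]\big)\Big)^2\le\sum_j\E N_j^2\ll(\varepsilon+o(1))\kappa^2 .
$$
By \eqref{eq:first}, $\kappa^{-1}\E[N_j\mid\F_{X_j}]\to\alpha_j$ in $L^1$. Together with \eqref{eq:omitted}, this gives
$$
\limsup_{x\to\infty}\,\E\Big|\frac{\#\{n\le x:M(n)\in B\}}{\kappa}-\frac{|B|}{\pi V_\infty}\Big|\ll\sqrt\varepsilon .
$$
Now let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poisson}]
Take $r=r_x$, so that $\kappa=1$. For $2\le n\le n_0$ there is a prime in $(n/2,n]$, and hence $\Prob(M(n)\in B_r)\ll r\to0$. By \eqref{eq:omitted}, the count in the theorem equals $\sum_jN_j$ outside an event of probability $O(\varepsilon)+o(1)$.

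Fix $0\le\theta<1$. We have $(1-\theta)^{N}=1-\theta N+O(N(N-1))$ for integers $N\ge0$, and $e^{-\theta\alpha_j}=1-\theta\alpha_j+O(\alpha_j^2)$. Put $U_j=\E[e^{-\theta\alpha_j}\mid\F_{X_0}]$, which tends to $e^{-\theta\alpha_j}$ in $L^1$. Lemma~\ref{lem:block} and the finiteness of $\E V_\infty^{-2}$ give
$$
\E\big|\E[(1-\theta)^{N_j}\mid\F_{X_j}]-U_j\big|\ll(\varepsilon t_j)^2+o(1).
$$
In $\E\prod_j(1-\theta)^{N_j}$, replace the factors by the $U_j$ one at a time, starting with the last. At the $j$-th replacement, all other factors are $\F_{X_j}$-measurable and lie in $[0,1]$. We obtain
$$
\E(1-\theta)^{\sum_jN_j}=\E\prod_jU_j+O(\varepsilon)+o(1)=\E\exp\Big(-\frac{\theta|B|}{\pi V_\infty}\Big)+O(\varepsilon)+o(1).
$$
Letting $x\to\infty$ and then $\varepsilon\to0$ gives convergence of the probability generating functions, which proves the theorem.
\end{proof}

\end{document}
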